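\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\h{\mathfrak{h}}
\def\g{\mathfrak{g}}
\def\ft{\mathfrak{t}}
\def\fs{\mathfrak{s}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\cT{\mathcal{T}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cP{\mathcal{P}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rank}{rank}

\title[Exceptional Hitchin systems and secants]{Exceptional Hitchin systems, secants of Kummer varieties, and the Schottky problem}
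\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Analogues of Fay's trisecant identity are found for the Prym--Tyurin varieties of types $E_6$, $E_7$ and $E_8$, which are the Abelian varieties of the exceptional Hitchin systems on the projective line. Their Kummer varieties carry configurations of $27$ five-secants, $63$ six-secants and $135$ eight-secants. In particular, the Kummer variety of a general principally polarized Abelian sixfold has five-secants. We then prove a converse: a single non-degenerate configuration in general position produces a cameral cover, and places the Abelian variety in the closure of the Prym--Tyurin locus of the root system or of a subsystem.
\end{abstract}

\maketitle

\section{Introduction}

This paper extends the secant geometry of Jacobians and Prym varieties to Kanev's Prym--Tyurin varieties of types $E_6$, $E_7$ and $E_8$. Throughout, $k=5,6,8$ in these three cases. We prove the following.
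\begin{enumerate}
\item The theta function of every such variety satisfies $k$-term analogues of Fay's identity. They give a curve of configurations of $27$, $63$ or $135$ $k$-secants of the Kummer variety (Theorem~\ref{thm:fay}).
\item The Kummer variety in $\PP^{63}$ of a general principally polarized Abelian sixfold has a one-parameter family of five-secants (Corollary~\ref{cor:six}).
\item Conversely, a principally polarized Abelian variety with \emph{one} non-degenerate configuration in general position is a limit of Prym--Tyurin varieties attached to the root system or to a subsystem. For example, an indecomposable one with such a configuration of $27$ five-secants is a Jacobian or lies in the closure of the $E_6$ locus (Theorem~\ref{thm:main}).
\item General position holds for the general Prym--Tyurin variety of each large dimension (Proposition~\ref{prop:generic}). In every dimension it may be replaced by a condition on the coefficients of the secant relations, which always holds in (1).
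\end{enumerate}

Let $(A,\Theta)$ be a principally polarized Abelian variety of dimension $g\ge1$, with theta function $\theta$ on its universal cover $V$. Let $K:V\to\C^{2^g}$ be the vector of second order theta functions. A \emph{$k$-secant} is a linear dependence among $k$ values of $K$.

Let $Q$ be the root lattice of type $E_n$, $n=6,7,8$. A \emph{frame} is a congruence class modulo $2Q$ of vectors $\mu\in Q$ with $(\mu,\mu)=4$. There are $27$, $63$ or $135$ frames, and each consists of $k$ mutually orthogonal pairs $\pm\mu_1,\dots,\pm\mu_k$. We call a homomorphism $\phi:Q\to V$ a \emph{secant configuration} if for every frame
\[
K\big(\phi(\mu_1)/2\big),\ \dots,\ K\big(\phi(\mu_k)/2\big)
\quad\text{are linearly dependent.}
\]
Put $\theta_\nu(Z)=\theta(Z+\phi(\nu))$, and let $\Theta_\nu\subset A$ be its divisor. We call $\phi$ \emph{non-degenerate} if $\phi(Q)$ is Zariski dense in $A$, and $\Theta_\alpha$ has no component in common with $\Theta$ for any root $\alpha$. General position (Definition~\ref{def:gp}) asks that certain intersections of $k-2$ of the $\Theta_\nu$ are not contained in the union of six others.

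Jacobians have trisecants \cite{F1}, and Krichever \cite{Kr} proved Welters' conjecture that one trisecant characterizes them. Prym varieties have quadrisecants \cite{BD,F2}, and Grushevsky and Krichever \cite{GK} characterized the closure of the Prym locus by a symmetric pair of quadrisecants. They ask in \cite[\S1]{GK} whether Prym--Tyurin varieties of higher order admit a similar characterization. Our results answer this for the exceptional types, under the hypotheses above.

The two classical cases suggest that $(m+2)$-secants should go with exponent $m$; see \cite{Ab} for conditional results in that direction. The exceptional varieties have exponents $6$, $12$ and $60$, so their secants are much shorter than this suggests. What governs the sequence $3,4,5,6,8$ is the size of a frame in $A_3,D_4,E_6,E_7,E_8$.

Our starting point is the work of Hodge and Mulase \cite{HM}, who realize the Hitchin systems for $GL_n$ and $Sp_{2m}$ as KP-type equations. For exceptional groups we replace the Sato Grassmannian by the highest weight orbit in the basic representation, whose equations are due to Kac and Wakimoto \cite{KW}. The secant identities are those of its equations that contain no derivatives.

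For the converse we are given neither vector fields nor the coefficients of the relations. We first show that the coefficients are rigid. We then obtain commuting vector fields on $A$ from a cubic syzygy among the secant relations. This step uses a connectedness property of the root system that fails in type $A$. The vector fields give a Lax pair, from which we build a Higgs bundle on $\PP^1$ parametrized by $A$.

Several ingredients are borrowed. The Abelian varieties were introduced by Kanev \cite{K1}; see also Donagi \cite{Do}. Their polarizations were compared with determinant bundles by Lange and Pauly \cite{LP}. The dressing method and its relation to tau functions are from \cite{DS,HoM}. Recovering a curve from a finite-dimensional space of flows is the idea of Mulase \cite{M} and Li--Mulase \cite{LM}. Reading vector fields off sections of $\cO_\Theta(\Theta)$ is standard in the work on Novikov's and Welters' conjectures \cite{Sh,Kr}.

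We do not know whether a single $k$-secant suffices for the converse, nor whether general position holds in small dimensions such as $g=6$.

Sections~\ref{sect:prym} and \ref{sect:basic} collect what is needed on cameral covers and on the basic representation. The identities are proved in Section~\ref{sect:fay}. Section~\ref{sect:coeff} treats the coefficients and general position, Section~\ref{sect:flows} constructs the vector fields, and Section~\ref{sect:curve} reconstructs the cover.

\section{Root lattices and Prym varieties of cameral covers}
\label{sect:prym}

Let $R\subset Q$ be the roots, $W$ the Weyl group, and $\h=Q\otimes\C$. Two points of $Q$ are \emph{adjacent} if they differ by a root. Edges, triangles and tetrahedra are sets of $2$, $3$ and $4$ pairwise adjacent points. We use two standard facts.
\begin{itemize}
\item[(R1)] The orthogonal complement in $Q$ of a root is a root lattice, of type $A_5$, $D_6$ or $E_7$. So is that of an $A_2$, of type $2A_2$, $A_5$ or $E_6$.
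\item[(R2)] The graph $R$ is connected, and so is the set of common neighbors of the two ends of an edge.
\end{itemize}
The last set is the set of weights of an irreducible representation of $A_5$, $D_6$ or $E_7$, of dimension $20$, $32$ or $56$.

A \emph{cameral cover} is a connected smooth Galois cover $\pi:X\to\PP^1$ with group $\Gamma\subset W$. It defines sheaves on $\PP^1$, in the classical topology,
\[
\cQ=(\pi_*Q)^\Gamma,\qquad \ft=\big(\pi_*(\h\otimes\cO_X)\big)^\Gamma,\qquad \cT=\ft/2\pi i\cQ .
\]
The image $\Lambda$ of $H^1(\PP^1,\cQ)$ in $(Q\otimes H^1(X,\mathbb{R}))^\Gamma\cong H^1(\PP^1,\ft)$ is a lattice. The \emph{Prym variety} of the cover is
\[
P=H^1(\PP^1,\ft)/\Lambda,
\]
polarized by the cup product $\Xi$ on $H^1(\PP^1,\cQ)$. This is $|\Gamma|^{-1}$ times the form induced from $X$. If $\h^\Gamma=0$ and the local monodromies are $w_i$, an Euler characteristic count gives
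\begin{equation}\label{eq:dim}
2\dim P=\sum_i\rank(1-w_i)-2n .
\end{equation}

We identify $H^1(X)$ with $H_1(X)$, and represent the class $\sum_\gamma\gamma(\sum_i\nu_i\otimes c_i)$ by the chain $\sum_i\nu_i\otimes c_i$. By Poincar\'e duality, $\Lambda$ consists of the chains that avoid the ramification points and have zero boundary modulo $\Gamma$.

The cover is \emph{simple} if each $w_i$ is the reflection in a root $\alpha_i$. Choose the usual system of arcs $c_i$ from a base point of $X$ to the corresponding ramification points. Since $(1-w_i)Q=\Z\alpha_i$, shrinking loops onto these arcs shows that $\Lambda$ consists of the classes
\begin{equation}\label{eq:thimble}
\sum m_i\,\alpha_i\otimes c_i,\qquad m_i\in\Z,\quad \sum m_i\alpha_i=0 .
\end{equation}

\begin{lem}[cf.\ Kanev \cite{K1}]\label{lem:principal}
For a simple cover, $\Xi$ is principal.
\end{lem}

\begin{proof}
The local coinvariants $Q/\Z\alpha_i$ are torsion-free, so $R\mathcal{H}om(\cQ,\Z)=\cQ^*$, where $\cQ^*=(\pi_*Q^*)^\Gamma$. Hence $H^1(\cQ^*)\to\Hom(H^1(\cQ),\Z)$ is onto. Since $(\alpha_i,Q)=\Z$, the quotient $\cQ^*/\cQ$ is the constant sheaf $Q^*/Q$, which has no $H^1$ on $\PP^1$. Thus $H^1(\cQ)\to H^1(\cQ^*)$ is onto as well.
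\end{proof}

The group of a simple cover is the Weyl group of a subsystem of $R$. By (\ref{eq:thimble}), $(P,\Xi)$ is a product over the irreducible components $R'$ of this subsystem. We denote by $\cK_g(R')\subset\mathcal{A}_g$ the locus of $g$-dimensional factors of type $R'$. It consists of Jacobians in type $A$, and of Prym varieties of \'etale double covers in type $D$. The members of $\cK_g(R)$ are the \emph{Prym--Tyurin varieties of type $R$}.

Suppose that the cover is simple and $\Gamma=W$. Then $H^2(\cQ)$ is the group of $W$-coinvariants of $Q$, which is zero, so $P=H^1(\PP^1,\cT)$. Let $x\in X$ be unramified, and choose the coordinate $z$ so that $\pi(x)=\infty$. The point $x$ identifies $\ft$ with $\h\otimes\cO$ near $\infty$. The $\cT$-torsor with transition function $z^\nu$ at $\infty$ is a point $\phi_x(\nu)\in P$. We use the same symbol for any lift of $\phi_x:Q\to P$ to the universal cover.

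\section{The basic representation and Hirota equations}
\label{sect:basic}

Fix a bimultiplicative $\eps:Q\times Q\to\{\pm1\}$ with $\eps(\nu,\nu)=(-1)^{(\nu,\nu)/2}$. Then $\eps(\mu,\nu)\eps(\nu,\mu)=(-1)^{(\mu,\nu)}$. The simple Lie algebra $\g$ has root vectors $e_\alpha$ with $(e_\alpha,e_{-\alpha})=-1$ and $[e_\beta,e_\gamma]=\eps(\beta,\gamma)e_{\beta+\gamma}$ for $\beta+\gamma\in R$. Put $f_\alpha=-e_{-\alpha}$.

Let $G$ be the simply connected group and $t=z^{-1}$. Let $G_1\subset G[[t]]$ be the kernel of evaluation at $t=0$, and $T_1=\exp(t\h[[t]])$. For $Y\in\g((t))$ we write $Y=Y_++Y_-$ with $Y_+\in\g[z]$ and $Y_-\in t\g[[t]]$.

By Frenkel--Kac \cite{FK}, the basic representation is
\[
\mathbb{V}=\bigoplus_{\nu\in Q}\mathrm{Sym}(z\h[z])\otimes e^\nu .
\]
The loop $z^\nu$ acts on it by $S_\nu(v\otimes e^\lambda)=\eps(\lambda,\nu)\,v\otimes e^{\lambda+\nu}$. Let $\langle0|$ be the $G[z]$-invariant functional dual to $e^0$. For $\psi\in G_1$ with coefficients in a $\C$-algebra, put
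\[
\tau_\nu(\psi)=\langle0|\,\psi e^\nu .
\]
This depends only on $\psi T_1$. We have $\tau_0=1$. If $\psi=\exp(t\xi_1+\cdots)$, then $\tau_\alpha=(\xi_1,e_\alpha)$ for $\alpha\in R$.

The big cell of the affine Grassmannian is the complement of the divisor of $\langle0|$ (see \cite{Ku}). Hence $\tau_\nu(\psi)$ is invertible exactly when there is a Birkhoff factorization
\begin{equation}\label{eq:birk}
\psi z^\nu=L\psi',\qquad L\in G[z],\quad\psi'\in G_1 .
\end{equation}
The factorization is unique, and $\langle0|\psi S_\nu=\tau_\nu(\psi)\langle0|\psi'$. In particular,
\begin{equation}\label{eq:shift}
\tau_\lambda(\psi')=\eps(\lambda,\nu)\,\tau_{\lambda+\nu}(\psi)/\tau_\nu(\psi).
\end{equation}

\begin{lem}[Kac--Wakimoto \cite{KW}]\label{lem:hirota}
For every $\sigma\in Q$ the $\tau_\nu=\tau_\nu(\psi)$ satisfy
\begin{equation}\label{eq:H}
H_\sigma\overset{\rm def}{=}\sum_{\{u,v\}}\eps(u,\sigma)\,\tau_u\tau_v=0,
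\end{equation}
where the sum is over unordered pairs with $u+v=\sigma$ and $(u-v,u-v)=4$.
\end{lem}

\begin{proof}
If $\{a,a+\mu\}$ is one of the pairs, the others are $\{a+\beta,a+\gamma\}$, where $\beta,\gamma$ are orthogonal roots with sum $\mu$. Thus (\ref{eq:H}) is equivalent to
\begin{equation}\label{eq:H2}
\tau_a\tau_{a+\mu}=\sum_{\{\beta,\gamma\}}\eps(\beta,\gamma)\,\tau_{a+\beta}\tau_{a+\gamma}.
\end{equation}
Let $u_i,u^i$ be dual bases of $\g$. The Casimir operator
\[
\Omega=\sum_{i,m}u_it^m\otimes u^it^{-m}-L_0\otimes1-1\otimes L_0
\]
commutes with $\psi\otimes\psi$ and is annihilated by $\langle0|\otimes\langle0|$. The vertex operator formulas give
\[
\Omega(e^a\otimes e^{a+\mu})=-2\,e^a\otimes e^{a+\mu}+\sum_{(\beta,\gamma)}\eps(\beta,\gamma)\,e^{a+\beta}\otimes e^{a+\gamma},
\]
with ordered pairs $(\beta,\gamma)$. This proves (\ref{eq:H2}).
\end{proof}

Now let the coefficient ring carry commuting derivations $\partial_h$, linear in $h\in\h$. For $q=\sum q_\alpha f_\alpha$ put $\nabla_h=\partial_h+zh+[q,h]$. These operators commute if and only if $q$ satisfies the \emph{$N$-wave equations}
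\begin{equation}\label{eq:N}
\partial_hq_\alpha=\sum_{\{\beta,\gamma\}\subset R,\ \beta+\gamma=\alpha}\eps(\beta,\gamma)(\beta,h)\,q_\beta q_\gamma\qquad(h\perp\alpha).
\end{equation}
A \emph{dressing} of $q$ is a $\psi\in G_1$ such that $\psi^{-1}\nabla_h\psi\in\partial_h+zh+t\h[[t]]$ for all $h$. It satisfies $\tau_\alpha(\psi)=q_\alpha$.

\begin{lem}[\cite{DS,HoM}]\label{lem:dress}
A solution of \emph{(\ref{eq:N})} has a unique dressing of the form $\exp(\sum\xi_mt^m)$ with $\xi_m\perp\h$, and all its dressings agree modulo $T_1$. If $\psi$ is a dressing, then $\psi'$ of \emph{(\ref{eq:birk})} is a dressing of another solution.
\end{lem}

\begin{proof}
For one regular $h$, the $\xi_m$ are determined recursively, since $\ad h$ is invertible on $\h^\perp$. A series commuting with $\psi^{-1}\nabla_h\psi$ modulo $\h((t))$ is $\h$-valued, as one sees from its lowest term outside $\h$. So $\psi$ works for all $h$.

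The operator $L^{-1}\nabla_hL$ is polynomial in $z$. It is also the conjugate of $\psi^{-1}\nabla_h\psi$ by $\psi'$, so it has the form $\partial_h+zh+[q',h]+O(t)$. The remainder must therefore vanish.
\end{proof}

\section{Secant identities on Hitchin fibers}
\label{sect:fay}

Riemann's addition formula reads
\begin{equation}\label{eq:riemann}
\theta_u(Z)\theta_v(Z)=K\big(Z+\phi(u+v)/2\big)\cdot K\big(\phi(u-v)/2\big).
\end{equation}
Thus $\phi$ is a secant configuration exactly when the $k$ products $\theta_u\theta_v$ occurring in each non-empty sum (\ref{eq:H}) are linearly dependent.

\begin{Def}
A configuration $\phi$ is \emph{standard} if $\tau_\nu=e^{B(\nu,\nu)}\theta_\nu$ satisfies (\ref{eq:H}) for some complex symmetric bilinear form $B$ on $Q$.
\end{Def}

\begin{thm}[Exceptional Fay identities]\label{thm:fay}
Let $P\ne0$ be the Prym variety of a simple cover $X$ with group $W$. For every unramified $x\in X$, the homomorphism $\phi_x$ is a standard secant configuration of $(P,\Xi)$. For all but countably many $x$ it is non-degenerate and $Q\to P$ is injective.
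\end{thm}

\begin{proof}
\emph{Step 1: a family of $G$-bundles.}
Choose a $W$-equivariant map $a:X\setminus\pi^{-1}(\infty)\to\h$ with generically regular values. The Kostant section gives an element of $\g[z]$ with the same invariant polynomials. Its centralizer is identified with $\ft$ outside finitely many points.

At each of these points, and at $\infty$, take a local coordinate $u$. Tori over $\C((u))$ have trivial $H^1$. So an element of $G((u))$ conjugates the completion of $\ft$ to the standard $\h[[u]]$ or, at a branch point, to $\alpha^\perp[[u]]\oplus\C[[u]](e_\alpha+uf_\alpha)$. Modifying the trivial bundle by these elements, we obtain a $G$-bundle $E_0$ with $\ft\subset\ad E_0$. It has an action of $\cT$, and a reduction to the maximal torus near $\infty$.

Let $\cP$ be the group of $\cT$-torsors trivialized at the point $\infty$. It is an extension of $P$ by a torus. Twisting $E_0$ by $p\in\cP$ gives a bundle $E_p$ framed at $\infty$. If $E_p$ is trivial, compare its global trivialization with a local trivialization of the torus reduction, both extending the frame. This gives $\psi(p)\in G_1/T_1$. Write $\tau_\nu(p)=\tau_\nu(\psi(p))$. If $p_\nu\in\cP$ is the torsor defined by $z^\nu$, then $\psi(p+p_\nu)$ is obtained from $\psi(p)$ by (\ref{eq:birk}).

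\emph{Step 2: the divisor of non-trivial bundles.}
The stack of $G$-bundles on $\PP^1$ is the quotient of the affine Grassmannian $Gr$ by $G[z]$, and $H^0(Gr,\cO(1))=\mathbb{V}^*$ \cite{Ku}. So $\langle0|$ descends to a section of a line bundle on the stack, which vanishes exactly at the non-trivial bundles. Let $\Delta\subset P$ be the zero scheme of its pull-back.

Every bundle is a modification of $E_0$ at $\infty$. Restricted to these modifications, the section is therefore a non-zero functional on $\mathbb{V}$. Its values on $\mathrm{Sym}(z\h[z])\otimes e^\nu$ give, up to a unit, the Taylor series of the section along the twists by $\exp(z\h[z])z^\nu$. These subspaces span $\mathbb{V}$, and all these twists are points of $P$. Hence $\Delta\ne P$.

The same description at $E_p$ shows that $\tau_\nu(p)$ is the ratio of the values of the section at $p+p_\nu$ and at $p$. So $\tau_\nu$ is meromorphic on $\cP$, with divisor pulled back from $T^*_{\phi_x(\nu)}\Delta-\Delta$.

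\emph{Step 3: $\Delta$ is a theta divisor.}
Define $j_\nu:P\to\Jac(X)$ by contraction with $\nu$, and $i_\nu:\Jac(X)\to P$ by $c\mapsto\sum_w w(\nu\otimes c)$. They are adjoint with respect to $\Xi$ and the polarization of $\Jac(X)$.

The function $\tau_\nu$ has weight $\pm\nu$ under change of frame. So $T^*_{\phi_x(\nu)}\Delta-\Delta$ is the class of the fiber at $x$ of the family of line bundles $j_{\pm\nu}(p)$. The bundle $E_0$, and hence $\Delta$, also serves for a general point $x'\in X$, and $\phi_x(\nu)-\phi_{x'}(\nu)=\pm i_\nu(x-x')$. By autoduality of the Jacobian, the homomorphisms $P\to\Pic^0(P)$ defined by $\Delta$ and $\Xi$ agree, up to a fixed sign, on all $i_\nu(x-x')$. These points generate $P$, and $\Delta$ is effective. Thus $\Delta$ is a translate of the theta divisor. After twisting $E_0$ we may assume that it is the divisor of $\theta$.

\emph{Step 4: the constants.}
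Lift $V\to P$ to a homomorphism $V\to\cP$. On $V$, both $\tau_\nu$ and $\theta_\nu/\theta_0$ have constant multipliers, and they have the same divisor. Therefore
\[
\tau_\nu(Z)=\kappa_\nu e^{l_\nu(Z)}\,\theta_\nu(Z)/\theta_0(Z),
\]
with $\kappa_\nu\ne0$ and $l_\nu$ linear. By (\ref{eq:shift}), $\tau_\nu(Z+\phi_x(\mu))$ equals $\tau_{\mu+\nu}(Z)/\tau_\mu(Z)$ times a character in $\nu$. Hence $l_\nu$ is additive in $\nu$, and $\kappa_{\mu+\nu}/\kappa_\mu\kappa_\nu$ is a symmetric bicharacter $e^{2B(\mu,\nu)}$. So $\kappa_\nu$ is $e^{B(\nu,\nu)}$ times a character. Characters cancel in (\ref{eq:H}), and Lemma~\ref{lem:hirota} shows that $\phi_x$ is standard.

\emph{Step 5: non-degeneracy.}
Let $P'\neq0$ be a quotient Abelian variety of $P$. The $\nu$ for which $x\mapsto\phi_x(\nu)\in P'$ is constant form a proper, saturated, $W$-stable subgroup of $Q$, which must be zero. There are countably many $P'$. So outside a countable set of $x$, each $\phi_x(\nu)$ with $\nu\ne0$ has infinite order in every $P'$. This gives density and injectivity. Taking for $P'$ the indecomposable factors of $P$ gives the condition on components.
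\end{proof}

\begin{cor}\label{cor:six}
The Kummer variety of a general principally polarized Abelian sixfold has a one-parameter family of sets of five distinct, linearly dependent points.
\end{cor}

\begin{proof}
By \cite[Theorem~0.1]{ADFIO}, a general sixfold is Kanev's Abelian subvariety of $\Jac(C)$, where $C=X/W(D_5)$ and $X$ is a simple $W(E_6)$-cover with $24$ branch points. The polarization of $\Jac(C)$ restricts to six times its principal polarization. Contraction with a minuscule weight maps $P$ onto this subvariety. It pulls the polarization back to $6\Xi$, because $\sum_\lambda(\lambda,\nu)^2=6(\nu,\nu)$ for the $27$ weights $\lambda$. Thus the sixfold is $(P,\Xi)$. The five points are distinct since $(\mu_i\pm\mu_j)/2$ is a root, and they move with $x$ by Step~5.
\end{proof}

On a very general sixfold, the least algebraic multiple of the minimal curve class is $6$ \cite{EGS}. So five-secants do not force a curve of three times the minimal class.

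\section{Rigidity of the coefficients}
\label{sect:coeff}

A \emph{prism} is a set $\Pi=\{0,\beta\}+\{0,\gamma,\delta\}$, where $\gamma,\delta$ are adjacent roots orthogonal to the root $\beta$.

\begin{Def}\label{def:gp}
A homomorphism $\phi$ is in \emph{general position} if for every prism $\Pi$ there is a set $\Sigma$ of $k-2$ pairwise adjacent points, each adjacent to all points of $\Pi$, such that
\[
\bigcap_{\nu\in\Sigma}\Theta_\nu\ \not\subset\ \bigcup_{\nu\in\Pi}\Theta_\nu .
\]
\end{Def}

Sets $\Sigma$ with these adjacencies exist. Let $\alpha_1,\dots,\alpha_{k-2}$ be the nodes of the extended Dynkin diagram from the branch node to the affine node. Let $\beta$ be the first node of a second arm, and $\gamma,\delta-\gamma$ the first two nodes of the third. Then the points $-(\alpha_1+\cdots+\alpha_i)$ form such a set. All subsystems $A_1+A_2$ are $W$-conjugate, so this covers every prism.

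\begin{lem}\label{lem:linear}
Let $M$ be a divisible Abelian group. Let $c_\alpha:\alpha^\perp\cap Q\to M$, $\alpha\in R$, be homomorphisms with $c_{-\alpha}=-c_\alpha$. Suppose that $c_{\beta+\gamma}=c_\beta+c_\gamma$ on $\{\beta,\gamma\}^\perp$ whenever $\beta+\gamma\in R$. Then there is a bi-additive $b:Q\times Q\to M$ such that $c_\alpha=b(\alpha,\cdot)$ on $\alpha^\perp$.
\end{lem}

\begin{proof}
Subtracting a bi-additive map, we may assume that $c$ vanishes for the simple roots $\alpha_i$. If $\alpha_i+\alpha_j$ is a root, then $c_{\alpha_i+\alpha_j}=(\alpha_i,\cdot)m_{ij}$ for some $m_{ij}\in M$. The Dynkin diagram is a tree, so we can write $m_{ij}=d_i-d_j$. After subtracting $b(\alpha_i,\cdot)=(\alpha_i,\cdot)d_i$, the $c_\alpha$ vanish in heights $1$ and $2$.

A root $\alpha$ of height $m\ge3$ is a sum of two positive roots in $m-1$ ways. Take two of them, $\beta+\gamma$ and $\beta'+\gamma'$. By induction $c_\alpha$ vanishes on $\{\alpha,\beta\}^\perp$ and on $\{\alpha,\beta'\}^\perp$. The roots $\alpha,\beta,\beta'$ span a lattice $A_3$. It is saturated in $Q^*$, since every non-zero class of $A_3^*/A_3$ contains a vector of square length at most $1$, while the minimum of $Q^*$ is at least $4/3$. So pairing with these three roots maps $Q$ onto $\Z^3$. The two subgroups therefore generate $\alpha^\perp$, and $c_\alpha=0$.
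\end{proof}

\begin{prop}\label{prop:rigid}
A secant configuration in general position is standard.
\end{prop}

\begin{proof}
Choose a non-trivial relation for each frame. By (\ref{eq:riemann}) we can write it as $\sum\eps(u,u+v)c(u-v)\theta_u\theta_v=0$, with $c$ an even function.

Take a prism $\Pi$, and a point $Z$ at which $\theta_\nu$ vanishes for $\nu\in\Sigma$ and for no $\nu\in\Pi$. The diagonals of a square face of $\Pi$ are two of the $k$ pairs of one relation. The points of $\Sigma$ are adjacent to both ends of a diagonal, so they belong to the other $k-2$ pairs, one to each. At $Z$ the relation thus has only two terms. Every square is a face of a translate of a prism. Hence no coefficient vanishes, and the relations become
\[
\theta_a\theta_{a+\mu}=\sum_{\{\beta,\gamma\}}\eps(\beta,\gamma)\,r(\beta,\gamma)\,\theta_{a+\beta}\theta_{a+\gamma},
\qquad r(\beta,\gamma)=\frac{c(\beta-\gamma)}{c(\beta+\gamma)}.
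\]

At $Z$, the ratio $\theta_{a+\beta}/\theta_a$ is multiplied by $\eps(\beta,\eta)r(\beta,\eta)$ when $a$ moves by $\eta$ inside $\{0,\gamma,\delta\}$. Therefore
\[
r(\beta,\gamma)\,r(\beta,\delta-\gamma)=r(\beta,\delta).
\]
By (R1), $r(\beta,\cdot)$ extends to a character of $\beta^\perp\cap Q$. Since $r$ is symmetric, (R1) also shows that these characters satisfy the hypotheses of Lemma~\ref{lem:linear} with $M=\C^*$. So $r$ is the restriction of a bicharacter $b$.

We claim that $b$ is symmetric. This is clear on orthogonal roots. If $(\beta,\beta')=1$, choose a root $\gamma\perp\beta$ with $(\gamma,\beta')=1$, and put $\gamma'=\beta+\gamma-\beta'$. The definition of $r$ gives
\[
r(\beta-\beta',\beta-\gamma')\,r(\beta,\gamma)=r(\beta',\gamma').
\]
Expanding this in terms of $b$ leaves $b(\beta,\beta')=b(\beta',\beta)$, which proves the claim. Write $b=e^{-2B}$ with $B$ symmetric. Then $e^{B(\nu,\nu)}\theta_\nu$ satisfies (\ref{eq:H2}).
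\end{proof}

\begin{prop}\label{prop:generic}
For all large $g$, the configuration $\phi_x$ is in general position for a general pair $(X,x)$, where $X$ is a simple $W$-cover with $\dim P=g$.
\end{prop}

\begin{proof}
The pairs form an irreducible family \cite{K2}, and the condition is constructible. So it suffices to find, for each $\Pi$, one pair for which the $\Theta_\nu$, $\nu\in\Sigma$, meet transversally at a point outside $\bigcup_\Pi\Theta_\nu$. Such a point persists under deformation.

Let $\psi=\exp(\sum\xi_mt^m)$ with $\xi_m\perp\h$ and $\xi_1=f_\beta+f_\gamma+f_\delta$. The points of $\Sigma$ are roots other than $\beta,\gamma,\delta$, so $\tau_\nu(\psi)=0$ on $\Sigma$. By (\ref{eq:H2}), $\tau_\nu(\psi)\ne0$ on $\Pi$.

Fix a regular $h\in\h$. The infinitesimal twist by $hz^m$ changes $\psi$ by $(\Ad(\psi)hz^m)_-\psi$. It changes $\xi_1$ by $[\xi_{m+1},h]$ plus a polynomial in $\xi_1,\dots,\xi_m$. We may thus choose $\xi_2,\dots,\xi_{|R|+1}$ so that these variations span $\h^\perp$.

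Write $2g+2n=d|R|-2j$ with $0\le j<|R|/2$. Consider $\Phi\in\g[z]$ of degree $d$ such that $z^{-d}\Phi\equiv\Ad(\psi)h$ modulo $t^{|R|+2}$, and such that at $j$ fixed points $\Phi$ takes a fixed value in $\h$ killed by exactly one pair of roots. The number of conditions is bounded independently of $d$. For large $d$ and general $\Phi$, Bertini's theorem shows that the eigenvalues of $\Phi$ have monodromy $W$, and that the discriminant has $j$ double zeros and $2g+2n$ simple ones.

The normalized cameral cover is then simple, and $\dim P=g$ by (\ref{eq:dim}). The centralizer of $\Phi$ is $\ft$, since $\Phi$ is regular at the simple zeros and is holomorphically diagonalizable near the double ones. We can therefore use the trivial bundle as $E_0$ in Step~1 of Theorem~\ref{thm:fay}, and $p=0$ is the required point.
\end{proof}

\section{From secants to commuting flows}
\label{sect:flows}

In the last two sections $\phi$ is a standard non-degenerate configuration on $(A,\Theta)$, and $\tau_\nu=e^{B(\nu,\nu)}\theta_\nu$. For an edge $\{a,b\}$ and $h\perp b-a$ put
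\[
N_{ab}(h)=\sum_{\{\beta,\gamma\}\subset R,\ \beta+\gamma=b-a}\eps(\beta,\gamma)(\beta,h)\,\tau_{a+\beta}\tau_{a+\gamma}.
\]
Then $N_{ba}=-N_{ab}$.

\begin{lem}[Cubic syzygy]\label{lem:triangle}
If $h$ is orthogonal to the sides of a triangle $\{a,b,c\}$, then
\[
\tau_aN_{bc}(h)+\tau_bN_{ca}(h)+\tau_cN_{ab}(h)=0 .
\]
\end{lem}

\begin{proof}
The system (\ref{eq:H2}) is invariant under lattice translations, so let $a=0$ and $s=b+c$. Let $Y$ be the set of common neighbors of $0,b,c$. The two points in a term of $N_{bc}$ have square lengths $0,6$ or $2,4$. In the first case the coefficient is zero. The other sides behave in the same way, so the left-hand side is
\[
\sum_{y\in Y}(y,h)\,\tau_y\big[\eps(b,c)\eps(y,s)\,\tau_0\tau_{s-y}+\eps(y,c)\,\tau_b\tau_{c-y}-\eps(y,b)\,\tau_c\tau_{b-y}\big].
\]
We claim that this equals
\[
\sum_{y\in Y}\eps(b,c)\eps(y,s)\,(y,h)\,\tau_y\,H_{s-y},
\]
which is zero. The pairs $\{0,s-y\}$, $\{b,c-y\}$ and $\{c,b-y\}$ of $H_{s-y}$ give the three terms in the bracket. Every other pair $\{u,v\}$ lies in $Y$, and $y,u,v$ are mutually orthogonal roots with sum $s$. The monomial $\tau_y\tau_u\tau_v$ occurs once for each of its three indices, always with the sign $\eps(b,c)\eps(y,u)\eps(y,v)\eps(u,v)$. Its total coefficient is a multiple of $(y+u+v,h)=(s,h)=0$.
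\end{proof}

We view $D_{ab}=N_{ab}/\tau_a\tau_b$ as a rational function on $A$ with values in $\h/\C(b-a)$. It is the translate of $D_{0,b-a}$ by $\phi(a)$.

\begin{prop}\label{prop:U}
There is a linear map $U:\h\to V$ such that, on the divisor $\theta=0$,
\[
\partial_{U(h)}\theta=-N_{0\alpha}(h)/\tau_\alpha\qquad(\alpha\in R,\ h\perp\alpha).
\]
\end{prop}

\begin{proof}
We work with germs of meromorphic functions at a zero $p\in V$ of $\theta$. A \emph{potential} on a subset of $Q$ assigns an $\h$-valued germ $w_a$ to each of its points, so that $w_b-w_a\equiv D_{ab}$ modulo $b-a$ along every edge.

A potential on an edge $\{a,b\}$ extends uniquely to a triangle $\{a,b,c\}$. Indeed, $w_c$ must lie on two non-parallel lines, and they meet by Lemma~\ref{lem:triangle}. The value $w_c$ is a linear function, with constant coefficients, of $w_a,w_b,D_{ac},D_{bc}$. The potential also extends to any tetrahedron containing the triangle, since three pairwise meeting lines with independent directions are concurrent. So a potential on an edge extends to its \emph{star}, which consists of the edge and the common neighbors of its ends.

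A \emph{chain} is a sequence of edges in which consecutive edges lie in a triangle. Potentials can be transported along chains. We need the following observation.

\smallskip
$(*)$ \emph{Let $J\subset Q$ contain no two adjacent points. A chain whose first and last edges avoid $J$ can be replaced by a chain that avoids $J$ and gives the same transport.}
\smallskip

A maximal run of edges through $\lambda\in J$, together with the edges before and after it, has the form
\[
\{v_0,v_1\},\ \{\lambda,v_1\},\ \dots,\ \{\lambda,v_m\},\ \{v_m,v_{m+1}\}.
\]
The transport induces a potential on each $\{v_i,v_{i+1}\}$. By (R2), we can join $v_{i-1}$ to $v_{i+1}$ by a path of common neighbors of $\lambda$ and $v_i$. The edges from $v_i$ to the points of this path form a chain from $\{v_{i-1},v_i\}$ to $\{v_i,v_{i+1}\}$. It lies in the star of $\{\lambda,v_i\}$, so it gives the same transport. It also lies in $\lambda+R$, so it avoids $J$. This proves $(*)$.

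By (R2), any two edges of $Q$ are joined by a chain, and any two edges of $R$ are joined by a chain in $R$. By density there is an edge $\{\mu,\mu'\}$ with $\tau_\mu(p)\tau_{\mu'}(p)\ne0$. Choose a holomorphic potential on it, transport it to an edge in $R$, and extend it to the vertex $0$. Further transport inside $R$ does not change $w_0$, because each triangle of $R$ forms a tetrahedron with $0$.

Let $E$ be a germ of prime divisor at $p$, and let $J$ be the set of $\nu$ with $\tau_\nu|_E=0$. By non-degeneracy $J$ contains no two adjacent points. Prolong the chain inside $R$ to any edge $\{\alpha,\beta\}$ that avoids $J$. By $(*)$, $w_\alpha$ and $w_\beta$ have no pole along $E$, and hence neither has $\tau_0w_0$. It follows that $\tau_0w_0$ is holomorphic at $p$.

If $\tau_0|_E=0$, then every root $\alpha$ is allowed in this argument, and on $E$ we find
\[
(\tau_0w_0,h)=-N_{0\alpha}(h)/\tau_\alpha\qquad(h\perp\alpha).
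\]
These equations determine $\tau_0w_0$ on the divisor $\theta=0$, and show that it has the automorphy of $\theta$. Thus it is a global section of $\h\otimes\cO_\Theta(\Theta)$. The derivatives of $\theta$ identify $H^0(\Theta,\cO_\Theta(\Theta))$ with $V$, which gives $U$.
\end{proof}

By the proposition, $D_{ab}(h)-\partial_{U(h)}\log(\tau_b/\tau_a)$ has no pole along $\Theta_a$. By antisymmetry it has none along $\Theta_b$. So it is a constant $c_{b-a}(h)$. By Lemmas~\ref{lem:triangle} and \ref{lem:linear}, $c_\alpha(h)=C(\alpha,h)$ for a bilinear form $C$ on $\h$.

Let $T=\Hom(Q,\C^*)$ be the adjoint torus, and replace $\tau_\nu$ by the function $y^\nu\tau_\nu(Z)$ on $V\times T$. The ratios $\tau_\nu/\tau_\mu$ then descend to rational functions on an extension $\mathbb{A}$ of $A$ by $T$. Let $\partial_h$ be the invariant vector field on $\mathbb{A}$ that lifts $\partial_{U(h)}$ and satisfies $\partial_hy^\nu=C(\nu,h)y^\nu$. We have established the following.

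\begin{prop}\label{prop:nwave}
For every edge $\{a,b\}$ and $h\perp b-a$,
\begin{equation}\label{eq:edge}
\partial_h(\tau_b/\tau_a)=N_{ab}(h)/\tau_a^2 .
\end{equation}
Equivalently, $q^\nu_\alpha=\eps(\alpha,\nu)\tau_{\nu+\alpha}/\tau_\nu$ solves \emph{(\ref{eq:N})} for every $\nu\in Q$.
\end{prop}

\section{Reconstruction of the cameral cover}
\label{sect:curve}

By density, the affine open sets $A_\nu=A\setminus\Theta_\nu$ cover $A$. Let $\mathbb{A}_\nu\subset\mathbb{A}$ be their preimages. Let $\psi_\nu$ be the normalized dressing of $q^\nu$ given by Lemma~\ref{lem:dress}. It is regular on $\mathbb{A}_\nu$ and $T$-equivariant. Since $B$ is bilinear, translation by $\phi(\mu)$ lifts to a translation of $\mathbb{A}$ that pulls $q^\nu$ back to $q^{\nu+\mu}$ for all $\nu$. It pulls $\psi_\nu$ back to $\psi_{\nu+\mu}$.

\begin{lem}\label{lem:glue}
On $\mathbb{A}_\mu\cap\mathbb{A}_\nu$ there is a unique $L_{\mu\nu}\in G[z]$, with regular coefficients, such that $\psi_\mu z^{-\mu}\in L_{\mu\nu}\psi_\nu z^{-\nu}T_1$.
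\end{lem}

\begin{proof}
Fix a root $\alpha$. The two systems $\tau_\lambda(\psi_0)$ and $\tau_\lambda/\tau_0$ agree on $R\cup\{0\}$. Both satisfy (\ref{eq:H2}), so they agree on all vectors of square length $4$. By Lemma~\ref{lem:dress} and (\ref{eq:shift}), both satisfy (\ref{eq:edge}) with $a=\alpha$.

Let $\beta$ be a root with $(\alpha,\beta)=1$. In $N_{\alpha\beta}(\alpha+\beta)$ the term $\tau_0\tau_{\alpha+\beta}$ has coefficient $\pm3$, and all other indices have square length $2$ or $4$. So the systems agree at $\alpha+\beta$. The only point of $\alpha+R$ that remains is $2\alpha$. It occurs in $N_{\alpha,\alpha+\beta}(h)$ through the single term $\pm(\alpha,h)\tau_{2\alpha}\tau_\beta$, and we can choose $h\perp\beta$ with $(\alpha,h)\ne0$. Thus the systems agree on $\alpha+R$.

Consequently the factor $\psi'$ of $\psi_0z^\alpha$ is a dressing of $q^\alpha$. By translation, the factor $\psi'$ of $\psi_\mu z^\alpha$ lies in $\psi_{\mu+\alpha}T_1$. Using (\ref{eq:shift}) and induction on the number of roots needed to write $\lambda$, we obtain
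\[
\tau_\lambda(\psi_\mu)=\eps(\lambda,\mu)\,\tau_{\lambda+\mu}/\tau_\mu\qquad(\lambda,\mu\in Q).
\]
So $\tau_{\nu-\mu}(\psi_\mu)$ is a unit on $\mathbb{A}_\mu\cap\mathbb{A}_\nu$, and the factor $\psi'$ of $\psi_\mu z^{\nu-\mu}$ is a dressing of $q^\nu$. Uniqueness follows from $G[z]\cap G_1=1$.
\end{proof}

By uniqueness, the $L_{\mu\nu}$ form a $T$-equivariant cocycle. We use it to glue the Lie algebra bundles $\mathbb{A}\times^T\g$ on the sets $A_\nu\times\C$. We extend the result across $z=\infty$ by the lattices $\Ad(\psi_\nu z^{-\nu})\g[[t]]$, using \cite{BL}. This gives a bundle of Lie algebras $\cG$ on $A\times\PP^1$ with two properties.
\begin{itemize}
\item[(G1)] Its completion along $A\times\infty$ is the direct sum of $\h\otimes\cO_A[[t]]$ and one line bundle for each $f_\alpha$. The latter restricts to $\cO(\Theta_\alpha-\Theta)$ on $A\times\infty$.
\item[(G2)] Translation by $\phi(\mu)$ lifts to $\cG$ over $A\times\C$. At $\infty$ the lift is the identity on $\h[[t]]$, and it shifts the lattice of $f_\alpha$ by $z^{\pm(\alpha,\mu)}$, with a fixed sign.
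\end{itemize}

Let $\fs$ be the direct image of $\cG$ on $\PP^1$. The line bundles in (G1) have no sections. By the theorem on formal functions, the completion of $\fs$ at $\infty$ is $\h[[t]]$. So $\fs$ is a vector bundle of rank $n$, whose sections commute with one another and are invariant under (G2). They are our Higgs fields.

\begin{lem}\label{lem:bound}
We have $\dim H^1(\PP^1,\fs)\le g$.
\end{lem}

\begin{proof}
For $a\in z\h[z]$ put
\[
F_{\mu\nu}=\frac{\langle0|\psi_\lambda\,a\,e^{\nu-\lambda}}{\langle0|\psi_\lambda\,e^{\nu-\lambda}}-\frac{\langle0|\psi_\lambda\,a\,e^{\mu-\lambda}}{\langle0|\psi_\lambda\,e^{\mu-\lambda}} .
\]
Multiplying $\psi_\lambda$ by an element of $T_1$ adds the same quantity to both ratios, and $a$ commutes with every $S_\nu$. By Lemma~\ref{lem:glue}, $F_{\mu\nu}$ is therefore independent of $\lambda$. It is a rational function on $A$ with poles bounded by $\Theta_\mu+\Theta_\nu$. These functions form a \v{C}ech cocycle, and we obtain a linear map $z\h[z]\to H^1(A,\cO_A)$.

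Suppose that $a$ is in the kernel, so that $F_{\mu\nu}=F_\nu-F_\mu$ with $F_\mu$ regular on $A_\mu$. Taking $\nu$ adjacent to $\mu$, we see that $F_\mu$ is a section of $\cO(\Theta_\mu)$, hence a constant. Since $F_{\mu+\lambda,\nu+\lambda}$ is a translate of $F_{\mu\nu}$, we get $F_{\mu\nu}=(c,\nu-\mu)$ for some $c\in\h$.

Put $Y=\Ad(\psi_\lambda)(a-c)$, and let $Y_1$ be its coefficient of $t$. As operators on $\mathbb{V}$, $\psi_\lambda a\psi_\lambda^{-1}$ and $\Ad(\psi_\lambda)a$ differ by a scalar. Evaluating on $\psi_\lambda e^\alpha$ gives
\[
(Y_1,e_\alpha)=q^\lambda_\alpha\big(F_{\lambda,\lambda+\alpha}-(c,\alpha)\big)=0 .
\]
Now $Y$ commutes with the operators $\nabla_h$ of $q^\lambda$. Hence the polynomial $[\nabla_h,Y_+]$ equals $-[h,Y_1]+O(t)$, and so it is zero. As in Lemma~\ref{lem:dress}, the series $a'=\Ad(\psi_\lambda^{-1})Y_+$ is then $\h$-valued.

It is the only $\h$-valued series congruent to $a-c$ modulo $t$ for which $\Ad(\psi_\lambda)a'$ is a polynomial. This property is $T$-invariant and independent of $\lambda$. So the coefficients of $a'$ are regular on all of $A$, hence constant, and $a'\in H^0(\C,\fs)$. Thus $a$ has zero class in
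\[
H^1(\PP^1,\fs)=\h((t))\big/\big(H^0(\C,\fs)+\h[[t]]\big).
\]
Since $z\h[z]$ maps onto this space, the lemma follows.
\end{proof}

\begin{prop}\label{prop:cover}
There are a cameral cover $X$ with $\h^\Gamma=0$, an unramified point $x_0\in X$, and morphisms $\iota_\nu:X\to A$, additive in $\nu\in Q$, such that
\[
\iota_{\gamma\nu}(\gamma x)=\iota_\nu(x),\qquad \iota_\nu(x_0)=\phi(\nu).
\]
They induce an isogeny $\rho:P\to A$ with $\rho^*\Theta\equiv\Xi$.
\end{prop}

\begin{proof}
Choose $s\in H^0(\C,\fs)$ whose expansion $a\in\h((t))$ has pairwise distinct values $(\alpha,a)$. The invariant polynomials of $s$ depend only on $z$. So $a$ is a branch of an algebraic function with values in $\h$. Its Riemann surface is a cameral cover $\pi:X\to\PP^1$, and the branch is an unramified point $x_0$ over $\infty$.

On $A\times X$, let $\ell_\alpha\subset\pi^*\cG$ be the saturated eigensheaf of $\ad s$ with eigenvalue $-(\alpha,a)$. It is reflexive of rank one, hence a line bundle. Along $A\times\gamma x_0$ it is the summand of $f_{\gamma^{-1}\alpha}$ in (G1). Identify $A$ with $\Pic^0(A)$ by $\Theta$, and put
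\[
\iota_\alpha(x)=\ell_\alpha|_{A\times x}.
\]
The bracket $\ell_\beta\otimes\ell_\gamma\to\ell_{\beta+\gamma}$ and the Killing form $\ell_\alpha\otimes\ell_{-\alpha}\to\cO$ are isomorphisms on $A\times x$ for general $x$. So $\iota$ extends additively to $Q$, and it has the stated properties.

A chain $\sum\nu_i\otimes c_i$ representing an element of $\Lambda$ has zero boundary modulo $\Gamma$. Hence $\sum\int_{c_i}d\iota_{\nu_i}$ is a period of $A$. This defines $\rho$. Let ${}^t$ denote adjoints with respect to the polarizations. We have $\sum_\alpha(\alpha,\mu)\alpha=2h^\vee\mu$, where $h^\vee$ is the Coxeter number, and therefore
\[
\rho\rho^t=\frac1{2h^\vee|\Gamma|}\sum_{\alpha\in R}\iota_{\alpha*}\iota_{\alpha*}^t .
\]
Up to sign, $\iota_{\alpha*}^t:A\to\Jac(X)$ is the map $Z\mapsto\ell_\alpha|_{Z\times X}\otimes\ell_\alpha^{-1}|_{0\times X}$. By (G2), it sends $\phi(\mu)$ to
\[
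\pm\sum_{\gamma\in\Gamma}(\gamma^{-1}\alpha,\mu)\,[\gamma x_0].
\]
These divisors have degree zero, so $\h^\Gamma=0$. Applying $\iota_{\alpha*}$ and summing over $\alpha$ gives $\pm2h^\vee|\Gamma|\phi(\mu)$. By density and positivity, $\rho\rho^t=1$. In particular, $\rho$ is onto.

Every local section of $\fs$ acts on the $\ell_\alpha$ by regular functions on $X$. This embeds $\fs$ in $\ft$, which has the same rank. By Lemma~\ref{lem:bound},
\[
\dim P=\dim H^1(\ft)\le\dim H^1(\fs)\le g .
\]
So $\rho$ is an isogeny, and $\rho^t\rho=1$ says that $\rho^*\Theta\equiv\Xi$.
\end{proof}

If $X$ is simple, then $\rho$ is an isomorphism by Lemma~\ref{lem:principal}. The next lemma allows us to deform any other cover to a simple one without losing $A$.

\begin{lem}\label{lem:local}
The stabilizer in $\Gamma$ of a point $x\in X$ lies in the Weyl group of the subsystem $R_x=\{\alpha\in R\mid\iota_\alpha(x)=0\}$.
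\end{lem}

\begin{proof}
We may assume that $\pi(x)\ne\infty$. Away from $\infty$, filter $\pi^*\cG$ by the saturations of the partial sums of the $\ell_\alpha$ and of the lines spanned by a basis of $\fs$. The filtration is invariant under (G2), and a proper closed invariant subset is a finite union of fibers $A\times x'$. So the graded pieces are line bundles, which differ from $\cO$ or $\ell_\alpha$ by such fibers. Thus $\cG|_{A\times\pi(x)}$ is an iterated extension of copies of $\cO_A$ and of the $\iota_\alpha(x)$.

Distinct line bundles in $\Pic^0(A)$ have no non-zero homomorphisms or extensions between them. Hence the completion of $\cG$ along $A\times\pi(x)$ splits canonically according to these classes. The splitting is compatible with the bracket. Restricting to $0\in A$, we obtain a grading of a Lie algebra isomorphic to $\g[[u]]$ by a finitely generated subgroup of $A$. Its part of degree zero is generically spanned by $\fs$ and the $\ell_\alpha$ with $\alpha\in R_x$.

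A grading is an action of a diagonalizable group, and such actions are rigid. So the part of degree zero is $\g^0[[u]]$, where $\g^0$ is reductive with root system $R_x$. The Cartan subalgebra $\fs\otimes\C((u))$ of $\g^0((u))$ becomes conjugate to a constant one, by an inner automorphism, over a finite extension. Its monodromy therefore lies in $W(R_x)$.
\end{proof}

\begin{thm}[Characterization by secants]\label{thm:main}
Let $(A,\Theta)$ be a principally polarized Abelian variety of dimension $g$ with a non-degenerate secant configuration of type $R=E_6,E_7$ or $E_8$. Assume that the configuration is in general position, or that it is standard. Then $(A,\Theta)$ is a limit in $\mathcal{A}_g$ of Prym varieties of simple covers whose group is a reflection subgroup of $W$ of rank $n$.

If $(A,\Theta)$ is indecomposable, it lies in the closure of $\cK_g(R')$ for an irreducible subsystem $R'\subset R$. For $R=E_6$, it is then a Jacobian or lies in the closure of $\cK_g(E_6)$.
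\end{thm}

\begin{proof}
By Proposition~\ref{prop:rigid} the configuration is standard, so we have the cover $X$ of Proposition~\ref{prop:cover}. Let $w$ be the local monodromy at a ramification point $x$. By Lemma~\ref{lem:local} and \cite[Lemma~2]{Ca}, $w$ is a product of $\rank(1-w)$ reflections in roots of $R_x$. Split each branch point into that many nearby points, with these reflections as monodromy. We obtain a family of simple covers $X_\epsilon$ with group $\Gamma'\supset\Gamma$. By (\ref{eq:dim}), their Prym varieties have dimension $g$.

As $\epsilon\to0$, the covers degenerate to an admissible cover whose normalization contains $\Gamma'\times_\Gamma X$. The limit mixed Hodge structure on $(Q\otimes H^1(X_\epsilon,\mathbb{Q}))^{\Gamma'}$ thus has $(Q\otimes H^1(X,\mathbb{Q}))^\Gamma$ as a summand of its part of weight one. Both have dimension $2g$, so they coincide. By Proposition~\ref{prop:cover}, the periods of the Prym varieties converge to those of the polarized rational Hodge structure $H_1(A,\mathbb{Q})$.

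It remains to compare lattices. The lattice $\Lambda_\epsilon$ consists of the chains (\ref{eq:thimble}). In the limit, $c_i$ becomes an arc in $X$ from the base point $x_*$ to a point $x_i$ with $\alpha_i\in R_{x_i}$. The integral of $d\iota$ over such a chain projects to
\[
\sum m_i\big(\iota_{\alpha_i}(x_i)-\iota_{\alpha_i}(x_*)\big)=0\in A .
\]
Hence $\Lambda_\epsilon\subset H_1(A,\Z)$. Both lattices are unimodular, so they are equal, and the Prym varieties converge to $(A,\Theta)$.

A limit of non-trivial products is a product. So if $A$ is indecomposable, only one irreducible component of the root system of $\Gamma'$ contributes. Finally, the proper subsystems of $E_6$ of rank six are $A_5+A_1$ and $3A_2$, and an indecomposable limit of Jacobians is a Jacobian.
\end{proof}

\end{document}
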